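\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Non-loose Legendrians with $C^0$-Dense Isotopy Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$ we construct closed connected Legendrians in $\R^{2n+1}$ which are not loose, but whose Legendrian isotopy classes are dense in the space of all continuous maps. They are singular supports of compactly supported sheaves of finite rank, and Arnold's lower bound on the number of Reeb chords holds throughout their isotopy classes. We also show that a nonzero graded vector space is the microstalk of a sheaf on a $C^0$-dense Legendrian if and only if its Euler characteristic vanishes. The same criterion decides whether a connected Legendrian with this microstalk can be squeezed into a loose one, which answers a question of W.~Li. The proof combines a sheaf on a link of Legendrian spheres with an isotopy that absorbs these spheres into the zero section of a 1-jet bundle.
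\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and Background}
The 1-jet bundle $J^1(M)=T^*M\times\R$ of an $n$-manifold has the contact form $\alpha=dt-p\,dx$. An $n$-dimensional submanifold on which $\alpha$ vanishes is Legendrian, and its Reeb chords are the segments in the $t$-direction with both ends on it. We assume $n\geq 2$ throughout, and our main case is $\R^{2n+1}=J^1(\R^n)$.

Murphy \cite{Loose} found a class of Legendrians, the loose ones, that are governed by an $h$-principle. One consequence is that a loose Legendrian has the following property.

\begin{definition}
A closed connected Legendrian $\Lambda\subset\R^{2n+1}$ is \emph{$C^0$-dense} if every continuous map $\Lambda\to\R^{2n+1}$ is a uniform limit of Legendrian embeddings whose images are Legendrian isotopic to $\Lambda$.
\end{definition}

Loose Legendrians can also have very few Reeb chords: Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} used them to show that a closed manifold $N$ with trivial $TN\otimes\mathbb{C}$ has a Legendrian embedding with at most $\frac12|\chi(N)|+2$ chords.

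Legendrians with an augmentation or a sheaf are known to be rigid in both respects. First, they satisfy Arnold's inequality, which bounds the number of chords from below by half of the total Betti number \cite{EESduality,RizGol,Li}. Second, Dimitroglou Rizell and Sullivan \cite{RizS} proved that a Legendrian with an augmentation cannot be squeezed into a standard neighbourhood of a loose Legendrian. In particular it is not $C^0$-dense. Li \cite[Theorem 1.12]{Li} obtained the same conclusion from a compactly supported sheaf whose microstalk has odd Euler characteristic. He observed that the parity condition is needed for links, by considering three parallel copies of a loose Legendrian, and asked whether it can be dropped for connected Legendrians \cite[Section 6.5]{Li}. Other results on $C^0$-limits of Legendrians assume a lower bound on the lengths of chords, or the convergence of ambient contactomorphisms \cite{Nakamura,RizSlimits}.

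These results suggest that $C^0$-density characterizes looseness, or at least that it excludes nonzero sheaves. To our knowledge, all previously known $C^0$-dense Legendrians are loose. The purpose of this paper is to show that both expectations fail, and to determine which microstalks obstruct approximation.

\subsection{Results and Methods}
Write $\mathcal{Q}(\Lambda)$ for the set of Reeb chords, and call $\Lambda$ \emph{chord generic} if its projection to $T^*M$ has only transverse double points.

\begin{theorem}\label{main}
Let $N$ be a closed connected stably parallelizable manifold of dimension $n\geq 2$, for example a sphere or a torus. There are infinitely many pairwise non-isotopic Legendrians $\Lambda\subset\R^{2n+1}$, diffeomorphic to $N$, such that
\begin{enumerate}
\item $\Lambda$ is $C^0$-dense;
\item $\Lambda$ is the singular support of a compactly supported sheaf with two-dimensional microstalk, and in particular $\Lambda$ is not loose;
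\item every chord generic Legendrian $\Lambda'$ isotopic to $\Lambda$ satisfies
$$|\mathcal{Q}(\Lambda')|\geq\frac12\sum_{i=0}^n b_i(N;\Z/2\Z).$$
\end{enumerate}
\end{theorem}

Fix a field $\Bbbk$, and let $V\neq0$ be a finite dimensional $\Z$-graded vector space. We say that a closed Legendrian $\Lambda\subset J^1(M)$ \emph{carries} $V$ if there is a compactly supported sheaf on $M\times\R$ with singular support in $\Lambda$ whose microstalk on each component is a shift of $V$. Following \cite{RizS}, but allowing integral degrees, we say that $\Lambda$ can be \emph{squeezed into} a closed connected Legendrian $N$ if it can be isotoped into a standard neighbourhood of $N$ so that the projection to $N$ has odd degree, or has nonzero degree with both manifolds oriented.

\begin{theorem}\label{criterion}
For $n\geq 2$ and $V\neq 0$ the following are equivalent:
\begin{enumerate}
\item $\chi(V)=0$;
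\item some $C^0$-dense Legendrian in $\R^{2n+1}$ carries $V$;
\item some closed connected Legendrian in $\R^{2n+1}$ which carries $V$ can be squeezed into a loose Legendrian.
\end{enumerate}
In (2) and (3) the Legendrians can be taken to be spheres, and in (3) the degree can be taken to be one.
\end{theorem}

Thus, for connected Legendrians, the word ``odd'' in Li's theorem can be replaced by ``nonzero'', and no weaker condition on the microstalk suffices. The existence statements above come from the next theorem, in which $N$ need not be loose.

\begin{theorem}\label{approx}
Let $\iota\colon N\to J^1(M)$ be a Legendrian embedding of a closed connected manifold of dimension $n\geq 2$ whose stable Gauss map $N\to U/O$ is null-homotopic, and let $\chi(V)=0$. Then there is a Legendrian $\Lambda\subset J^1(M)$ carrying $V$ such that $\iota$ is a uniform limit of Legendrian embeddings whose images are all isotopic to $\Lambda$.
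\end{theorem}

\begin{remark}
We do not treat Legendrian knots or nontrivial stable Gauss maps. We also do not classify $C^0$-dense Legendrians. By Theorem \ref{criterion}, every $V$ carried by one has $\chi(V)=0$, and we do not claim that this condition implies density.
\end{remark}

The construction takes place in $J^1(N)$ and is then transplanted to a neighbourhood of $\iota(N)$. It has to overcome two difficulties. The sheaf must vanish on both sides of the front of $N$, which forces $\Lambda$ to have several sheets over every generic point of $N$. Nevertheless, a single isotopy class must contain representatives whose projections to $N$ are arbitrarily close to diffeomorphisms.

\subsubsection{Sheaves on links of saucers}
A \emph{saucer} is a Legendrian sphere whose front consists of two graphs over a disc, meeting in a cusp edge (Definition \ref{saucer}). A generating family with fiber a circle produces a sheaf on a link of saucers which is zero near $t=-\infty$ and equals $H^*(S^1)$ near $t=+\infty$. Taking cones and truncating, we obtain the following.

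\begin{theorem}\label{link}
Let $N$ be closed and $\chi(V)=0$. There are disjoint saucers $S_1,\dots,S_m\subset J^1(N)$, disjoint from the zero section $0_N$, such that $0_N\sqcup S_1\sqcup\dots\sqcup S_m$ carries $V$.
\end{theorem}

The Legendrian $\Lambda$ is a connected sum of the components of this link.

\subsubsection{Absorbing saucers}
The saucers are large and linked, so they cannot be shrunk. Instead we push doubled Legendrian discs through a saucer until it becomes a chain of small spheres, arranged along a path which nearly fills the original disc. We then widen the neck of the connected sum along the whole path. All isotopies take place near Legendrian discs, and these miss the other components by general position. The linking therefore plays no role.

\begin{theorem}\label{absorb}
Let $N$ be closed and connected, and let $\Lambda\subset J^1(N)$ be obtained from a link $0_N\sqcup S_1\sqcup\dots\sqcup S_m$, where the $S_j$ are saucers, by joining $S_1,\dots,S_m$ successively to the first component by connected sums. Then the zero section is a uniform limit of Legendrian embeddings of $N$ whose images are isotopic to $\Lambda$.
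\end{theorem}

\begin{remark}
The idea that a microstalk of even rank allows an odd number of sheets to cancel comes from Li's three-component example. Our connected sum is a case of Legendrian ambient surgery \cite{RizSurgery}. The cutting move resembles the chopping of wrinkles of Eliashberg and Mishachev \cite{Wrinkling}, and the necks it creates are the cusp sums that appear in Legendrian handle slides \cite{CasalsMurphy}. The proof of the obstruction in Theorem \ref{criterion} follows the strategy of \cite{RizS,Li}, with a propagation argument in place of barcodes.
\end{remark}

\subsection{Organization of the Paper}
Sections \ref{contact} and \ref{sheaves} collect what we need from contact topology and sheaf theory. Section \ref{construct} proves Theorem \ref{link} and shows that sheaves pass to connected sums and satellites. Section \ref{absorbing} proves Theorem \ref{absorb} and uses no sheaves. Section \ref{density} proves Theorems \ref{approx}, \ref{criterion} and \ref{main}.

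\section{Preliminaries in Contact Topology}\label{contact}

\subsection{Jet Bundles and $h$-Principles}
We write $\pi\colon J^1(M)\to M$ for the base projection. The front of a Legendrian is its image in $M\times\R$. The scaling $(x,p,t)\mapsto(x,\epsilon p,\epsilon t)$ is contact isotopic to the identity, and we denote the image of $\Lambda$ by $\epsilon\Lambda$. A standard neighbourhood of a Legendrian $N$ is the image of a fiberwise star-shaped neighbourhood of $0_N\subset J^1(N)$ under a contact embedding. Isotopies of closed Legendrians, parametrized or not, extend to compactly supported contact isotopies.

We use Gromov's $h$-principle for Legendrian immersions in its relative and $C^0$-dense form \cite[Chapter 16]{EM}. A formal Legendrian immersion of an $n$-manifold $P$ is a map $u$ together with a complex isomorphism $TP\otimes\mathbb{C}\cong u^*\ker\alpha$. If it is a genuine Legendrian immersion near a subpolyhedron $A$, then $u$ is a uniform limit of Legendrian immersions which agree with it near $A$.

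\begin{theorem}[Murphy \cite{Loose}]\label{murphy}
A closed connected loose Legendrian embedding $\iota\colon N\to\R^{2n+1}$, $n\geq2$, is Legendrian isotopic to embeddings arbitrarily close to any given continuous map.
\end{theorem}

Indeed, the map is close to a smooth embedding, and any two embeddings of $N$ in $\R^{2n+1}$ are smoothly isotopic \cite{Wu}. By \cite{Loose}, loose embeddings are $C^0$-dense in each formal class, and formally isotopic loose embeddings are isotopic.

\subsection{Saucers and Membranes}
Let $\varphi$ be a function on an $n$-manifold $Q$ with $0$ as a regular value. The Legendrian with front $t=\pm\varphi^{3/2}$ is
$$S(\varphi)=\{(x,\tfrac32 w\,d\varphi(x),w^3)\mid w^2=\varphi(x)\}\subset J^1(Q).$$
It is the double of the domain $\{\varphi\geq0\}$, and it meets the zero section cleanly along $\varphi^{-1}(0)$.

\begin{definition}\label{saucer}
A \emph{saucer} over a smoothly embedded closed disc $D\subset N$ is a Legendrian sphere in $J^1(N)$ with front $t=h\pm\varphi^{3/2}$. Here $h$ and $\varphi$ are smooth near $D$, $0$ is a regular value of $\varphi$, and $D=\{\varphi\geq0\}$.
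\end{definition}

\begin{definition}
A \emph{membrane} for a closed Legendrian $L\subset J^1(N)$ consists of a pair $(Q,\varphi)$ as above and a contact embedding $j\colon O\to J^1(N)$ of a neighbourhood of $0_Q\subset J^1(Q)$ such that $j^{-1}(L)=S(\varphi)\cap O$.
\end{definition}

The manifold $Q$ is open, and we freely shrink it to a neighbourhood of the compact part that is used. The map $j$ need not respect front projections.

\begin{lemma}\label{clean}
Let $Q\subset J^1(N)$ be a Legendrian which meets $L$ cleanly, and exactly along $Z=\varphi^{-1}(0)$. Then $Q$ is the zero section of a membrane with function $\varphi$, which may be prescribed near a compact set where one is already given. Moreover, every two-sided hypersurface $Z\subset L$ is the clean intersection of $L$ with a germ of Legendrian, which may be prescribed near a compact subset of $Z$.
\end{lemma}
\begin{proof}
Use the relative Legendrian neighbourhood theorem to work in $J^1(Q)$. Near $Z$ take coordinates $(z,s)\in Z\times\R$ with $s=\varphi$, and dual coordinates $(p_z,\sigma)$. The Legendrian germs meeting the zero section cleanly along $Z$ are graphs over $(z,\sigma)$. They are therefore exactly the germs
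$$L_g=\{s=-\partial_\sigma g,\ p_z=\partial_zg,\ t=g-\sigma\partial_\sigma g\},\qquad g(z,\sigma)=O(\sigma^2).$$
For $\gamma(z,\sigma)=O(\sigma^2)$, adding $(-\partial_\sigma\gamma,\partial_z\gamma,\gamma-\sigma\partial_\sigma\gamma)$ to $(s,p_z,t)$ preserves the contact form, fixes the zero section, and sends $L_g$ to $L_{g+\gamma}$. Such a map carries $S(\varphi)$ to $L$, and is the identity where they already agree. For the last statement, exchange the roles of $L$ and $Q$ and extend the function $g$.
\end{proof}

\begin{lemma}\label{extend}
Let $P$ be a compact $n$-manifold with corners, $Z\subset\partial P$ a union of faces, and $A\supset Z$ a subpolyhedron. Suppose that a formal Legendrian immersion $u\colon P\to J^1(N)$ is, near $A$, a Legendrian embedding meeting $L$ cleanly and exactly along $Z$. Let $v\colon P\to N$ be homotopic to $\pi u$ relative to $A$. Then there is a Legendrian embedding of $P$ which equals $u$ near $A$, meets $L$ only along $Z$, and has base projection arbitrarily close to $v$.
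\end{lemma}
\begin{proof}
After a small change of $v$ the homotopy is constant near $A$. Lift it to a homotopy of formal Legendrian immersions and apply the $h$-principle. Since $n+n<2n+1$, a generic perturbation supported away from $A$ removes all double points and all further intersections with $L$.
\end{proof}

\subsection{Isotopies and Connected Sums}\label{surgery}
Fix a membrane for $L$. Let $\Omega\supset\{\varphi\geq0\}$ be a smooth closed domain in $Q$ which agrees with $\{\varphi\geq0\}$ outside a compact set. Write $\Omega=\{\psi\geq0\}$, where $0$ is a regular value of $\psi$ and $\psi=\varphi$ outside a compact set. Choose $\lambda_\epsilon\colon\R\to\R$ with $0\leq\lambda_\epsilon'\leq1$ which is the identity on $(-\infty,\epsilon/2]$ and constant on $[\epsilon,\infty)$, and put
$$\varphi_\epsilon=\varphi+\lambda_\epsilon\circ\psi-\lambda_\epsilon\circ\varphi .$$
Then $\{\varphi_\epsilon\geq0\}=\Omega$. Wherever $\varphi_\epsilon\neq\varphi$, the positive parts of both functions tend to zero uniformly with $\epsilon$, and their differentials stay bounded. Hence, for small $\epsilon$, we may replace $S(\varphi)$ by $S(\varphi_\epsilon)$ inside $O$. We call the resulting Legendrian $L(\Omega)$. Its new part consists of two sheets over $\Omega\cap\{\varphi\leq0\}$, which converge to this set as $\epsilon\to0$.

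The construction works in compact families. So the isotopy class of $L(\Omega)$ depends only on the isotopy class of $\Omega$ among such domains.

\begin{definition}
A \emph{bridge} between two components $\Lambda_\pm$ of $L$ is a membrane with
$$Q=(-1-r,1+r)\times B,\qquad\varphi(s,y)=s^2-1,$$
where $r>0$, $B$ is an open $(n-1)$-disc and $\{\pm1\}\times B$ is mapped into $\Lambda_\pm$. The \emph{connected sum} along the bridge is $L(\Omega_\beta)$, where
$$\Omega_\beta=\{s^2\geq1-\beta(y)\}.$$
Here $\beta\geq0$ has compact support in $B$, $1$ is a regular value of $\beta$, and $\{\beta\geq1\}$ is a closed disc.
\end{definition}

Any two closed discs in $B$ are isotopic, so the isotopy class of the connected sum does not depend on $\beta$. An ambient contact isotopy transports a bridge together with its connected sum.

\section{Preliminaries in Sheaf Theory}\label{sheaves}

\subsection{Singular Supports and Microstalks}\label{microstalk}
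A sheaf means a bounded complex of sheaves of $\Bbbk$-vector spaces, and all functors are derived. We identify $J^1(M)$ with $T^{*,\infty}_{\tau>0}(M\times\R)$ by $p=-\xi/\tau$. We use the estimates of singular supports for proper direct images, non-characteristic inverse images and tensor products in \cite[Section 5.4]{KS}.

\begin{proposition}[microlocal Morse lemma {\cite[Corollary 5.4.19]{KS}}]\label{morse}
Let $f$ be a smooth function which is proper on the support of $\sF$. If $df\notin SS(\sF)$ on $\{a<f\leq b\}$, then $\Gamma(\{f\leq b\};\sF)\to\Gamma(\{f\leq a\};\sF)$ is an isomorphism. If $df\notin SS(\sF)$ on $\{a\leq f<b\}$, the same holds for open sublevel sets.
\end{proposition}

For a sheaf on an open interval with singular support in $\{\tau\geq0\}$, it follows that sections can be computed on any upper end of the interval. In particular they vanish if the support is compact. Similarly, sections with compact support can be computed on any lower end.

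Let $SS^\infty(\sF)\subset\Lambda$, where $\Lambda$ is a closed Legendrian. A point of $\Lambda$ is \emph{regular} if near it $\Lambda$ is the 1-jet of a function $h$. The \emph{microstalk} there is $\Gamma_{\{t\geq h\}}(\sF)_{(x,h(x))}$. If no other sheet of the front passes through the point, it is the fiber of the map from the stalk just above the front to the stalk just below.

We recall three facts from \cite[Section 7.5]{KS}. The microstalk is locally constant on the regular locus, and on each component of $\Lambda$ it is constant up to shift. If it is $W$ on the lower sheet of a cusp edge, then it is $W[-1]$ on the upper sheet. Finally, if the graph of $df$ meets the cone over $\Lambda$ transversally, then the local Morse group of $f$ at an intersection point is a shift of the microstalk, by an amount bounded in terms of $\Lambda$ alone.

The basic example is the constant sheaf with stalk $W$ on the \emph{lens}
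$$\{h-\varphi^{3/2}\leq t<h+\varphi^{3/2}\}.$$
Its singular support at infinity is the Legendrian with front $t=h\pm\varphi^{3/2}$, and its microstalk on the lower sheet is $W$.

\subsection{Isotopies and Loose Legendrians}

\begin{theorem}[Guillermou--Kashiwara--Schapira \cite{GKS}]\label{gks}
A compactly supported contact isotopy of $J^1(M)$ taking $\Lambda$ to $\Lambda'$ induces an equivalence between compactly supported sheaves with singular supports in $\Lambda$ and in $\Lambda'$. It preserves microstalks up to shift, and preserves them exactly outside the support of the isotopy.
\end{theorem}

In particular, carrying $V$ is a property of the isotopy class.

\begin{lemma}\label{nonloose}
A connected Legendrian which carries some $V\neq0$ is not loose.
\end{lemma}
\begin{proof}
This is well known. By \cite{Loose}, a loose Legendrian is isotopic to one whose front meets some box in the product of a zigzag and a disc. Restricting the sheaf to a plane containing the zigzag, the local argument of \cite[Proposition 5.8]{STZ} shows that the microstalk vanishes.
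\end{proof}

\section{Construction of the Sheaves}\label{construct}

\subsection{Links of Saucers}
Fix a closed manifold $N$. Call a graded vector space $A$ \emph{attainable} if there is a sheaf $\sA$ on $N\times\R$ with the following properties: it is zero for $t\ll0$; it is the constant sheaf with stalk $A$ for $t\gg0$; and $SS^\infty(\sA)$ is a finite disjoint union of saucers, along which the microstalks have dimension one.

\begin{lemma}\label{circle}
$H^*(S^1;\Bbbk)=\Bbbk\oplus\Bbbk[-1]$ is attainable.
\end{lemma}
\begin{proof}
Cover $N$ by finitely many open unit balls in coordinate charts. Normalize the functions $\exp(-1/(1-|x|^2))$ on these balls to a partition of unity $\rho_i$. The radial derivative of $\log\rho_i$ tends to $-\infty$ at the boundary of the $i$-th ball. So every small $c>0$ is a regular value of $\rho_i$, and $D_i=\{\rho_i\geq c\}$ is a closed disc.

On $S^1=\R/\Z$ choose bump functions $\kappa_i\geq0$ with integral $1$, supported in disjoint short intervals. We require that the only critical point of $\kappa_i$ inside its interval is a nondegenerate maximum, with value $1/c$ for a small $c$. As $\sum\rho_i=1$, there is a smooth function $f$ on $N\times S^1$ with
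$$\partial_\theta f(x,\theta)=1-\sum_i\rho_i(x)\kappa_i(\theta).$$
Inside the $i$-th interval there is an increasing coordinate $w$ with $1/\kappa_i=c+w^2$. With $b=\rho_i(x)-c$ we have $\partial_wf=a(w)(w^2-b)$, where $a>0$. Thus the fiberwise critical set is cut out transversally, and it is the union of the spheres $\{w^2=b\}$ over the discs $D_i$. The average of the two critical values over $x\in D_i$ is even in $\sqrt b$, and hence smooth in $x$. Their difference is
$$b^{3/2}\int_{-1}^1a(\sqrt b\,u)(1-u^2)\,du,$$
and the integral is a smooth positive function of $b$. Therefore $f$ generates one saucer over each $D_i$.

Add to $f$ a $C^1$-small function of $\theta$ which is constant on the support of each $\kappa_i$. This translates the saucers in the $t$-direction and creates no new critical points. By Sard's theorem for $f(x,\theta)-f(x,\theta')$, the saucers are disjoint for generic constants.

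Let $\sA$ be the direct image of $\Bbbk_{\{t\geq f(x,\theta)\}}$ under $N\times S^1\times\R\to N\times\R$. Its singular support lies in the Legendrian generated by $f$, and by Morse theory its microstalks have dimension one. It is zero for $t<\min f$, and constant with stalk $H^*(S^1;\Bbbk)$ for $t>\max f$.
\end{proof}

\begin{lemma}\label{cones}
Every finite dimensional $V$ with $\chi(V)=0$ is attainable.
\end{lemma}
\begin{proof}
Attainable spaces are closed under shifts. We claim that they are closed under cones. Let $\sA,\sB$ attain $A,B$, and let $\phi\colon A\to B$ be a linear map. Choose $T$ above the front of $\sA$, and translate $\sB$ so that it is supported in $\{t>T\}$. By Proposition \ref{morse}, for large $T'$,
$$\mathrm{Hom}(A_{N\times[T,\infty)},\sB)=\mathrm{Hom}(A,\Gamma(N\times\R;\sB))=\mathrm{Hom}(A,\Gamma(N\times(T',\infty);B)).$$
So $\phi$ extends to a morphism $\sA\to A_{N\times[T,\infty)}\to\sB$. The saucers of $\sA$ and $\sB$ are disjoint, and hence the cone of this morphism attains the cone of $\phi$.

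The fiber of the map $\Bbbk\oplus\Bbbk[1-2j]\to\Bbbk[1-2j]\oplus\Bbbk[-2j]$ which identifies the two copies of $\Bbbk[1-2j]$ is $\Bbbk\oplus\Bbbk[-1-2j]$. By Lemma \ref{circle} and induction, this space is attainable for all $j\geq0$. Any $V$ with $\chi(V)=0$ is a direct sum of shifts of such spaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{link}]
Let $\sA$ attain $V$, and translate it so that its saucers $S_j$ lie in $\{t<0\}$. The sheaf $\sA\otimes\Bbbk_{\{t<0\}}$ has compact support. Its singular support is $0_N\sqcup S_1\sqcup\dots\sqcup S_m$, and its microstalk is $V[-1]$ along $0_N$ and has dimension one along each $S_j$. For each $j$ add, as a direct summand, a constant sheaf on the lens of $S_j$ whose stalk completes this microstalk to a shift of $V$.
\end{proof}

\subsection{Connected Sums}

\begin{proposition}\label{sum}
Suppose that $L\subset J^1(N)$ carries $V$, where $N$ is connected, and let $\Lambda_\pm$ be two components of $L$. Then there is a bridge between them whose connected sum carries $V$.
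\end{proposition}
\begin{proof}
The statement is invariant under isotopies of $L$. In a regular sheet we can perform the product of a first Reidemeister move with a small $(n-1)$-sphere. This creates two cusp edges and a new sheet, whose microstalk is shifted by $+1$ or $-1$ as we wish. By repeating the move we find cusp points $y_\pm\in\Lambda_\pm$ whose lower sheets have the same microstalk $W$. By general position we may assume that $\pi(y_-)\neq\pi(y_+)$, and that no other point of $L$ has the same front projection as $y_+$.

Near $y_\pm$ the front has the form $t=h\pm\varphi^{3/2}$. Join $\pi(y_-)$ to $\pi(y_+)$ by an embedded arc which leaves both points transversally on the side $\varphi<0$. Give a thin neighbourhood $Q\subset N$ of the arc coordinates $(s,y)$ in which $\varphi=s^2-1$ near the ends. Extend $h$ to $Q$ so that its 1-jet over the interior of the arc misses $L$. After shrinking $Q$, addition of the 1-jet of $h$ defines a bridge. In this bridge the new part of $L(\Omega)$ has the actual front $t=h\pm\varphi_\epsilon^{3/2}$.

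Choose a small box $U\times I$ around the front projection of $y_+$, with $U\subset Q$ a ball, which meets the front only in this cusp and away from the top and bottom. Push a thin tongue of the domain $\{s\leq-1\}$ along the arc until its tip enters $U$. This gives a domain $\Omega_1$ such that $L(\Omega_1)$ is isotopic to $L$ and $\Omega_1\cap U$ has two contractible components. Let $\sF$ be the sheaf on $L(\Omega_1)$ given by Theorem \ref{gks}. The lower sheet of the tongue is joined to the old lower sheet near $y_-$ through regular points. So both lower sheets in the box have microstalk $W$.

We claim that on the box
$$\sF\simeq C_{U\times I}\oplus W_{\mathcal L_1},$$
where $C$ is a complex and $\mathcal L_1$ is the lens over $\Omega_1\cap U$. Let $q\colon U\times I\to U$ be the projection. The sheaves $q_*\sF$ and $q_!\sF[1]$ are the restrictions of $\sF$ to the top and bottom of the box, so they are constant. The two maps
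$$q^{-1}q_*\sF\to\sF\to q^!q_!\sF$$
are isomorphisms over $U\setminus\Omega_1$. Their composite is a map of constant sheaves, so it is an isomorphism everywhere. Thus $\sF=C_{U\times I}\oplus\sF'$, where $\sF'$ vanishes near the top and the bottom, and hence outside the closure of $\mathcal L_1$. Since $\tau\geq0$ on the singular support, each stalk of $\sF'$ equals the stalk just above it. So $\sF'$ vanishes off $\mathcal L_1$ and is locally constant with stalk $W$ on $\mathcal L_1$. The components of $\mathcal L_1$ are contractible, and the claim follows.

Now join the tongue to $\{s\geq1\}$ within a compact subset of $U$. This gives a domain $\Omega_2$ isotopic to $\Omega_\beta$, whose lens $\mathcal L_2$ agrees with $\mathcal L_1$ outside a compact subset of the box. Replacing $W_{\mathcal L_1}$ by $W_{\mathcal L_2}$ gives the required sheaf on $L(\Omega_2)$.
\end{proof}

\subsection{Satellites}
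A germ of generating family for $\iota\colon N\to J^1(M)$ is a function $G(x,\zeta)$ on an open set $E\subset M\times\R^k$, such that $0$ is a regular value of $\partial_\zeta G$ and the map $(x,\partial_xG,G)$ identifies $\{\partial_\zeta G=0\}$ with $\iota(N)$. By a theorem of Giroux and Latour, it exists if and only if the stable Gauss map is null-homotopic; see \cite[Theorem 2.4 and Proposition 2.6]{ACGK}. There is no condition at infinity, so this applies to loose Legendrians as well.

\begin{proposition}\label{satellite}
Suppose that the closed Legendrian embedding $\iota$ has a germ of generating family. Then $\iota$ extends to a contact embedding $\Phi$ of a neighbourhood of $0_N\subset J^1(N)$ with the following property. If $\Lambda\subset J^1(N)$ carries $V$, then so does $\Phi(\epsilon\Lambda)\subset J^1(M)$ for small $\epsilon>0$.
\end{proposition}
\begin{proof}
Identify $N$ with $\{\partial_\zeta G=0\}$, and shrink $E$ to a tubular neighbourhood with projection $\varpi\colon E\to N$. For $y\in N$ and small $\eta\in T_y^*N$, the implicit function theorem gives a unique $e=(x,\zeta)\in\varpi^{-1}(y)$ near $y$ at which the covector $dG+\varpi^*\eta$ has no $d\zeta$-component. Put
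$$\Phi(y,\eta,s)=\big(x,\ (dG+\varpi^*\eta)_e,\ G(e)+s\big).$$
Then $\Phi^*\alpha=ds-\eta\,dy$ and $\Phi|_{0_N}=\iota$, so $\Phi$ is a contact embedding near $0_N$.

Let $\sF$ be the given sheaf on $N\times\R$. Choose a compactly supported $\rho\colon E\to[0,1]$ which equals $1$ near $N$. Define
$$\mu\colon E\times\R\to E\times\R,\quad\mu(e,s)=(e,G(e)+\epsilon\rho(e)s),\qquad\sH=\mu_*(\varpi\times\id)^{-1}\sF .$$
The map $\mu$ is proper on the support. Where $\rho(e)=0$, the only possibly nonzero stalk of $\sH$ over $e$ is $\Gamma(\{\varpi(e)\}\times\R;\sF)$, and this vanishes because $\sF$ has compact support. So $\sH$ has compact support. Let $\sF'$ be its direct image on $M\times\R$.

A nonzero covector in $SS(\sF')$ comes from a covector $(\omega,\tau)\in SS(\sH)$ such that $\omega$ has no $d\zeta$-component. Its pullback by $\mu$ at some point $(e,s)$,
$$\big(\omega+\tau(dG+\epsilon s\,d\rho),\ \epsilon\rho\tau\big),$$
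lies in the singular support of $(\varpi\times\id)^{-1}\sF$. Suppose that $\rho\tau=0$. Then the pullback is zero. If $\tau=0$ this gives $\omega=0$. If $\tau\neq0$, then $\rho=0$, $d\rho=0$ and $\omega=-\tau\,dG$, which has a nonzero $d\zeta$-component. Both cases are impossible. Therefore $\tau>0$ and
$$-\omega/\tau=dG+\epsilon s\,d\rho+\epsilon\rho\,\varpi^*\eta\qquad\text{with }(\varpi(e),\eta,s)\in\Lambda .$$
Since $\Lambda$ is compact, the $d\zeta$-component of this equation gives $\partial_\zeta G=O(\epsilon)$. For small $\epsilon$ the point $e$ then lies in the region where $\rho\equiv1$, and the covector is $\Phi(\varpi(e),\epsilon\eta,\epsilon s)$. Hence $SS^\infty(\sF')\subset\Phi(\epsilon\Lambda)$.

Over that region $\mu$ is a diffeomorphism. Each point of $\Phi(\epsilon\Lambda)$ comes from exactly one point of $SS^\infty(\sH)$, and the equation for $e$ is cut out transversally. By \cite[Corollary 7.5.12]{KS}, a proper direct image with these properties preserves the microstalk up to shift.
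\end{proof}

\section{Absorbing Saucers}\label{absorbing}

In this section $N$ is closed and connected, with a fixed Riemannian metric. All small constants are much smaller than its injectivity radius, and $\dist$ also denotes the uniform distance of maps to $N$.

\subsection{Cutting a Saucer}
Let $X\subset\R^{n+1}$ be a smooth ball. Let $\Delta\subset X$ be a properly embedded $n$-disc which is isotopic, relative to its boundary, to a disc in $\partial X$, and let $o$ be an interior point of $\Delta$. To \emph{slit} $X$ along $(\Delta,o)$ means to remove a thin neighbourhood of the complement in $\Delta$ of a small disc around $o$. The result is again a ball. It consists of the two halves of $X$, joined by a short tube at $o$.

\begin{lemma}\label{cut}
Let $e\colon\partial X\to J^1(N)$ parametrize a component $S$ of a link $L$, and let $u\colon X\to N$ be continuous with $\dist(\pi e,u|_{\partial X})<\epsilon$. Then $S$ is isotopic, in the complement of the other components, to the image of a Legendrian embedding $e'\colon\partial X'\to J^1(N)$, where $X'$ is obtained by slitting $X$ along $(\Delta,o)$ and $\dist(\pi e',u|_{\partial X'})<\epsilon$.
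\end{lemma}
\begin{proof}
Let $E\subset\partial X$ be a disc isotopic to $\Delta$. In a standard neighbourhood of $S$, take the upper half of a thin saucer over $e(E)$ with $h=0$. This is a Legendrian disc which meets $L$ cleanly, and exactly along $e(\partial\Delta)$. Parametrize it by $\Delta$.

The maps $\pi e$ and $u$ are homotopic along short geodesics, and $E$ is homotopic to $\Delta$ in $X$. So the base projection of our disc is homotopic, relative to the boundary, to a map $v\colon\Delta\to N$ with $\dist(v,u|_\Delta)<\epsilon$. By Lemma \ref{extend} we may replace the disc by one whose base projection itself satisfies this inequality. Identify $(\Delta,o)$ with the unit disc and its centre. By Lemma \ref{clean}, a slight enlargement of the disc is a membrane with $\varphi(y)=|y|^2-1$.

The domains $\Omega_r=\{|y|\geq r\}$ for $0<r\leq1$ form an isotopy, so $L(\Omega_r)$ is isotopic to $L$, and the other components do not move. The new component consists of the two halves of $S$ and two copies of $\{r\leq|y|\leq1\}$. One copy is attached to each half, and the copies are joined along $|y|=r$. For small $r$ this is the structure of $\partial X'$. The copies can be taken arbitrarily close to the membrane, which gives the estimate.
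\end{proof}

Let $\Sigma_K\subset\R^{n+1}$ be the boundary of the set of points within distance $1$ of the segment $[0,K]\times\{0\}$, smoothed with rotational symmetry. Let $\sigma\colon\Sigma_K\to[-1,K+1]$ be the first coordinate.

\begin{proposition}\label{chain}
Let $S$ be a component of a link in $J^1(N)$ which is a saucer, and let $\epsilon>0$. Then $S$ is isotopic, in the complement of the other components, to the image of an embedding $e_+\colon\Sigma_K\to J^1(N)$ such that
$$\dist(\pi e_+,c\circ\sigma)<\epsilon .$$
Here $c\colon[-1,K+1]\to N$ is a smoothly embedded arc which maps intervals of length one to sets of diameter less than $\epsilon$.
\end{proposition}
\begin{proof}
Let $S$ lie over the disc $D$, and fix a radial homeomorphism $[0,1]^n\to D$. Divide the cube into $l^n$ equal cells, so small that their images have diameter much less than $\epsilon$. Round the corners of the cube very slightly to obtain a smooth convex body $C$, and approximate the homeomorphism by a diffeomorphism $C\to D$. Write $C=\{\varphi\geq0\}$, with $\varphi$ concave and $0$ a regular value, and put
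$$X=\{(y,w)\in C\times\R\mid w^2\leq\varphi(y)\}.$$
Let $u\colon X\to C\to D$ be the projection. Then $S$ has a parametrization $e$ by $\partial X$ with $\pi e=u$.

Order the cells along a snake. That is, pass through the $l$ slabs orthogonal to the last axis one after another, order the cells of the first slab by induction on the dimension, and reverse this order from each slab to the next. Consecutive cells share a face. The snake crosses each wall between adjacent slabs exactly once. Within a slab it crosses each wall between adjacent sub-slabs exactly once, and so on.

Slit $X$ along the walls between the slabs, then along the walls between the sub-slabs of each slab, and continue down to single cells. On each wall take $o$ to be the centre of the face crossed by the snake, with $w=0$. Later walls miss the earlier tubes. We apply Lemma \ref{cut} at each of these finitely many steps.

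The final ball consists of one small ball over each cell, with consecutive balls joined by tubes. An isotopy which moves points by at most a few cells carries it onto a thin tubular neighbourhood of the smoothed snake. This identifies its boundary with $\Sigma_K$, where unit length corresponds to one cell. Take $c$ to be the image of the snake in $D$.
\end{proof}

\subsection{Widening a Bridge}

\begin{proposition}\label{widen}
Let $L=\Lambda\sqcup S\sqcup L'\subset J^1(N)$, where $S$ is a saucer and $\Lambda$ is the image of an embedding $e\colon N\to J^1(N)$ with $\dist(\pi e,\id)<\delta$. Then the connected sum along any bridge between $\Lambda$ and $S$ is isotopic to $\Lambda'\sqcup L'$, where $\Lambda'$ is the image of an embedding $e'\colon N\to J^1(N)$ with $\dist(\pi e',\id)<\delta$.
\end{proposition}
\begin{proof}
Put $\delta_0=\dist(\pi e,\id)$ and choose $\epsilon$ much smaller than $\delta-\delta_0$. Below, $O(\epsilon)$ denotes a quantity bounded by a universal multiple of $\epsilon$. Apply Proposition \ref{chain} to $S$, transporting the bridge by the ambient isotopy. We have no control over the position of the bridge, and we will move the connected sum to a better place.

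\emph{Step 1: the feet of the bridge.}
Consider the arc $e\circ c$ in $\Lambda$ and a meridian of $S\cong\Sigma_K$, the latter parametrized by $\sigma$. Let $B\subset\R^{n-1}$ be a thin open disc around the segment $[-\frac12,K+\frac12]\times\{0\}$. Thicken the two arcs to embeddings $z_-\colon\overline B\to\Lambda$ and $z_+\colon\overline B\to S$. Both $\pi z_-(y)$ and $\pi z_+(y)$ lie within $\delta_0+O(\epsilon)$ of $c(y_1)$. Joining them through $c(y_1)$ by short geodesics gives a map
\begin{equation}\label{short}
v\colon[-1,1]\times\overline B\to N,\qquad v(\pm1,y)=\pi z_\pm(y),\qquad\dist(v(s,y),c(y_1))\leq\delta_0+O(\epsilon).
\end{equation}

Let $J=[0,K]\times\{0\}\subset B$, and let $B_0\subset B\setminus J$ be a small closed disc. Any two embeddings of an $(n-1)$-disc in a connected $n$-manifold are ambient isotopic. Isotopies of $\Lambda$ and $S$ within themselves extend to contact isotopies which preserve $L$. So we may assume that the given bridge is defined near $[-1,1]\times B_0$ and is attached by the restrictions of $z_\pm$.

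Sliding the foot in $\Lambda$ around a loop changes the homotopy class of the core of the bridge by that loop. As $\pi_1(\Lambda)\to\pi_1(N)$ is onto, we may also assume that the base projection of the bridge is homotopic to $v|_{[-1,1]\times B_0}$ relative to the feet.

\emph{Step 2: extending the bridge.}
Put
$$P=[-1,1]\times\overline B,\qquad Z=\{\pm1\}\times\overline B,\qquad A=Z\cup([-1,1]\times B_0).$$
By Lemma \ref{clean}, the zero section of the bridge extends to a Legendrian embedding of a neighbourhood of $A$ which meets $L$ cleanly along $z_\pm(\overline B)$. By the homotopy condition of Step 1, its base projection extends to a map $P\to N$ which equals $v$ near $[-1,1]\times J$. The formal Legendrian data extend over $P$, because $A$ is a deformation retract of $P$. Lemmas \ref{extend} and \ref{clean} now give a bridge over all of $B$ which agrees with the given one near $[-1,1]\times B_0$. Near $[-1,1]\times J$ its base projection satisfies the estimate in \eqref{short}.

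Up to isotopy, the connected sum along this bridge does not depend on $\beta$. If $\beta$ is supported in $B_0$, it is the original connected sum. We choose instead $\beta$ supported in a very thin neighbourhood of $J$, with $\{\beta\geq1\}$ a tubular neighbourhood of $J$. Let $\Lambda'\sqcup L'$ be the result.

\emph{Step 3: the parametrization.}
Inside the bridge, $\Lambda'$ is diffeomorphic to the hypersurface $\{s^2=w^2+1-\beta(y)\}$ by a map preserving $y$. Each of the halves $\pm s\geq0$ is a graph over the complement of the interior of the ball $\{w^2\leq\beta(y)-1\}$. Hence
$$\Lambda'\cong(\Lambda\setminus\operatorname{int}\nu_-)\cup_\partial(S\setminus\operatorname{int}\nu_+),$$
where $\nu_\pm$ are thin balls around the arcs $z_\pm(J)$. The gluing map extends to a diffeomorphism $\nu_-\to\nu_+$ which preserves the coordinate $y_1$.

The ball $\nu_+$ is carried to a half of $\Sigma_K$, cut out by a hyperplane containing the axis, by an isotopy which changes $\sigma$ by a bounded amount. Conjugating the reflection in this hyperplane, we obtain a diffeomorphism $\nu_+\to S\setminus\operatorname{int}\nu_+$ which is the identity on the boundary and changes $\sigma$ by a bounded amount. These bounds do not depend on $K$.

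Define $e'$ to be $e$ outside $e^{-1}(\nu_-)$, and on $e^{-1}(\nu_-)$ to be $e$ followed by
$$\nu_-\to\nu_+\to S\setminus\operatorname{int}\nu_+ .$$
Smoothing along the boundary and using the identification above, we get a diffeomorphism $e'\colon N\to\Lambda'$. If $e'(x)\neq e(x)$, then $x$ lies within $\epsilon$ of some $c(a)$. The point $e'(x)$ lies either close to the bridge with $y_1=a+O(1)$, or on $S$ with $\sigma=a+O(1)$. By \eqref{short} and Proposition \ref{chain}, in both cases
$$\dist(\pi e'(x),x)\leq\delta_0+O(\epsilon)<\delta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{absorb}]
Fix a small $\delta>0$, and let $L_j$ be the link obtained after $j$ connected sums. We claim that $L_j$ is isotopic to $e_j(N)\sqcup S_{j+1}\sqcup\dots\sqcup S_m$ for an embedding $e_j$ with $\dist(\pi e_j,\id)<\delta$. This holds for $j=0$. If it holds for $j-1$, transport the $j$-th bridge by the isotopy and apply Proposition \ref{widen}.

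Thus $\Lambda$ is isotopic to $e_m(N)$. After scaling the fibers of $J^1(N)$ by a small factor, $e_m$ is within $2\delta$ of the zero section.
\end{proof}

\section{Density, Squeezing and Reeb Chords}\label{density}

\subsection{Approximation}

\begin{proof}[Proof of Theorem \ref{approx}]
Start with the link of Theorem \ref{link} and apply Proposition \ref{sum} $m$ times. This gives a connected Legendrian $\Lambda_0\subset J^1(N)$ which carries $V$ and to which Theorem \ref{absorb} applies. Let $\Phi$ be as in Proposition \ref{satellite}, defined on a fiberwise star-shaped neighbourhood of $0_N$. For a small $\epsilon$, the Legendrian $\Lambda=\Phi(\epsilon\Lambda_0)$ carries $V$.

Let $e_i\to0_N$ be the embeddings of Theorem \ref{absorb}. For each $i$, scaling by a small factor $\epsilon_i$ moves the whole isotopy from $\Lambda_0$ to $e_i(N)$ into the domain of $\Phi$. So the embeddings $\Phi\circ(\epsilon_ie_i)$ have images isotopic to $\Lambda$, and they converge to $\iota$.
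\end{proof}

\begin{proposition}\label{dense}
Let $N$ be closed, connected and stably parallelizable, and let $\chi(V)=0$. There is a $C^0$-dense Legendrian $\Lambda_V\cong N$ in $\R^{2n+1}$ which carries $V$ and can be squeezed with degree one into a loose Legendrian.
\end{proposition}
\begin{proof}
Complexify a trivialization of $TN\oplus\R$. Since $U(n+1)/U(n)$ is $2n$-connected, the result is homotopic to the stabilization of a trivialization of $TN\otimes\mathbb{C}$. By the $h$-principle and general position this is realized by a Legendrian embedding, whose stable Gauss map is null-homotopic. Let $\iota$ be a loose embedding in its formal class, and let $\Lambda_V$ be given by Theorem \ref{approx}. An embedding close to $\iota$ projects to $\iota(N)$ with degree one.

Given a continuous map $g\colon N\to\R^{2n+1}$, Theorem \ref{murphy} provides the time-one map $\Psi$ of a contact isotopy with $\Psi\circ\iota$ close to $g$. If $e$ is close enough to $\iota$ and has image isotopic to $\Lambda_V$, then $\Psi\circ e$ is close to $g$ and has image isotopic to $\Lambda_V$.
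\end{proof}

\subsection{The Euler Characteristic Obstruction}
Fix $\eta=1/100$. The following lemma is an elementary case of propagation for sheaves.

\begin{lemma}\label{triangle}
Let $T\subset\R^2$ be the closed triangle with vertices
$$a=(0,t_0),\qquad b=(\pm2,t_0-4\eta),\qquad a'=(0,t_0-8\eta).$$
Let $\sF$ be a sheaf near $T$ with $SS(\sF)\subset\{|\xi|\leq\eta\tau\}$, which is locally constant near $b$ and near the side $[a,a']$. Then $\sF_a$ is a retract of $\sF_b$.
\end{lemma}
\begin{proof}
By symmetry take the sign $+$. The function $\ell=2\eta x-t$ has its minimum on $T$ at $a$ and its maximum along $[b,a']$. The conormals of the two slanted sides do not lie in $SS(\sF)$. Hence
$$SS(\sF\otimes\Bbbk_T)\subset SS(\sF)+SS(\Bbbk_T),$$
where $SS(\Bbbk_T)$ consists of the inward conormals.

We check that $d\ell=(2\eta,-1)$ lies in this sum only at $a$. In the interior and on the side $(b,a')$, a positive multiple of $d\ell$ would have to lie in $SS(\sF)$. On the side $(a,b)$, the covector $(2\eta(1+c),c-1)$ would have to lie in $SS(\sF)$ for some $c\geq0$. Neither satisfies $|\xi|\leq\eta\tau$. At the remaining points $\sF$ is locally constant, and $d\ell\in SS(\Bbbk_T)$ only at the minimum of $\ell$. Proposition \ref{morse} gives $\Gamma(T;\sF)\simeq\sF_a$.

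Nonzero covectors in $SS(\sF)$ are negative on the vector $a'-b$. So the same proposition gives $\Gamma([b,a'];\sF)\simeq\sF_b$. The composite of restrictions
$$\sF_a\simeq\Gamma(T;\sF)\to\Gamma([b,a'];\sF)\simeq\sF_b\to\sF_{a'}$$
also factors through $\Gamma([a,a'];\sF)$, and is therefore an isomorphism.
\end{proof}

Let $N$ be a closed connected $n$-manifold. Call a continuous map $g\colon N\to J^1(\R^n)$ \emph{slanted} if the points whose front projection lies in the box $[-3,3]^n\times[-4,4]$ form a coordinate cube $C=[-3,3]^n\subset N$, on which
$$g(x)=(x,\ p=0,\ t=x_1).$$
Slanted maps exist. Use this formula on a larger cube, and extend it over the rest of $N$ using that the complement of the box in $\R^{n+1}$ is $(n-1)$-connected.

\begin{proposition}\label{obstruction}
Let $g\colon N\to J^1(\R^n)$ be slanted, and let $\Lambda\subset J^1(\R^n)$ be a closed connected Legendrian which carries $V$. Suppose that the inclusion of $\Lambda$ is at distance less than $\eta$ from $g\circ r$, where $r\colon\Lambda\to N$ has odd degree, or has nonzero degree with both manifolds oriented. Then $\chi(V)=0$.
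\end{proposition}
\begin{proof}
Perturb $\Lambda$ so that its front is generic, and let $\sF$ be the sheaf. Inside $[-\frac52,\frac52]^n\times[-3,3]$ the front lies in $\{|t-x_1|<2\eta\}$, and $|p|<\eta$ on it. So $\sF$ is constant on the parts of this box above and below that slab. Call the two stalks $A$ and $B$. They are finite dimensional, since a generic vertical line meets finitely many sheets.

Restrict $\sF$ to the $(x_1,t)$-plane, which is non-characteristic. Lemma \ref{triangle} with $t_0=1$ and the sign $+$ shows that $A$ is a retract of $B$. With $t_0=-1$ and the sign $-$, it shows that $B$ is a retract of $A$. Hence $A\simeq B$.

At a regular point $y$ the microstalk is $V[d(y)]$ for a unique integer $d(y)$, whose parity changes across each cusp edge. All other singular points have codimension at least two. So $(-1)^d$ times the orientation pulled back from $\R^n$ extends to an orientation of $\Lambda$. Following a generic vertical segment near $x=0$ from $t=1$ to $t=-1$, we find
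$$0=\chi(A)-\chi(B)=\chi(V)\sum_y(-1)^{d(y)},$$
where the sum runs over the sheets that are crossed. This sum is the local degree of $\pi|_{r^{-1}(C)}$ near $0$. As $\pi$ is $\eta$-close to $r$ on $r^{-1}(C)$, it equals the local degree of $r$, which is nonzero by assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Proposition \ref{dense} for $N=S^n$ shows that (1) implies (2) and (3).

Assume (2). Isotope $\Lambda$ close to a slanted map defined on $\Lambda$, and apply Proposition \ref{obstruction} with $r$ a diffeomorphism. This gives (1).

Assume (3), so that $\Lambda$ lies in a standard neighbourhood of a loose Legendrian $N$. By Theorem \ref{murphy}, an ambient contact isotopy brings $N$ within $\eta/2$ of a slanted map. Scale $\Lambda$ towards $N$ in the transported neighbourhood, and apply Proposition \ref{obstruction} with $r$ the projection. This gives (1).
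\end{proof}

\subsection{Reeb Chords and Isotopy Classes}
We use the following combination of Li's duality, exact triangle and Morse inequality. Here $\dim$ denotes the total dimension of cohomology.

\begin{theorem}[Li {\cite[Sections 4 and 6.2]{Li}}]\label{li}
Let $\Lambda\subset J^1(\R^n)$ be closed, connected and chord generic. Let $\sF$ be a constructible sheaf with compact support, singular support in $\Lambda$ and microstalk $V$. There is an exact triangle
$$\mathrm{Hom}(\sF,\sF)^\vee[-n-1]\to\mathrm{Hom}(\sF,\sF)\to\Gamma(\Lambda;\mu hom(\sF,\sF))\xrightarrow{+1},$$
and $\dim\mathrm{Hom}(\sF,\sF)\leq(\dim V)^2\,|\mathcal{Q}(\Lambda)|$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Bbbk=\Z/2\Z$ and $V_j=\Bbbk\oplus\Bbbk[-2j-1]$ for $j\geq n$. The Legendrians $\Lambda_{V_j}$ of Proposition \ref{dense} satisfy (1), and they satisfy (2) by Lemma \ref{nonloose}.

We first record a bound on stalks. Let $\sF$ be a compactly supported sheaf on $\R^{n+1}$ with singular support in a closed connected Legendrian $\Lambda$, and let $W$ be its microstalk at a fixed generic point. We have $\Gamma(\R^{n+1};\sF)=0$. Apply Proposition \ref{morse} and the last fact of Section \ref{microstalk} to the squared distance from a generic point. It follows that the sections of $\sF$ over a generic open ball form a finite iterated extension of complexes $W[i]$ with $|i|\leq R$, where $R$ depends only on $\Lambda$. Such balls form a basis of the topology.

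To prove (3), perturb $\Lambda'$ to be real analytic without changing the number of chords. Its sheaf $\sF$ with microstalk $V_j$ is then weakly constructible, and it has finite dimensional stalks by the previous paragraph. The complex $\mu hom(\sF,\sF)$ is locally constant on $\Lambda'$ with stalk $\mathrm{End}(V_j)$. Its cohomology sheaves in degrees $\pm(2j+1)$ have rank one over $\Z/2\Z$, so they are constant. The one in degree $0$ is spanned by two idempotents, which act differently on the part of degree $2j+1$. So it is constant too. Since $2j+1>n$, the hypercohomology spectral sequence degenerates. Theorem \ref{li} now gives
$$4\sum_ib_i(N;\Z/2\Z)=\dim\Gamma(\Lambda';\mu hom(\sF,\sF))\leq2\dim\mathrm{Hom}(\sF,\sF)\leq8\,|\mathcal{Q}(\Lambda')|.$$

Finally, we show that a fixed $C^0$-dense Legendrian $\Lambda$ carries only finitely many of the $V_j$. Suppose that $\sF$ has microstalk $V_j$ at the fixed point. By the bound on stalks, its cohomology sheaves lie in degrees within $R$ of $0$ or of $2j+1$. The category of sheaves of vector spaces on $\R^{n+1}$ has finite homological dimension. So for large $j$ the truncation triangle splits:
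$$\sF\simeq\tau_{\leq R}\sF\oplus\tau_{>R}\sF .$$
The first summand has singular support in $\Lambda$, and for degree reasons its microstalk is $\Bbbk$. This contradicts Theorem \ref{criterion}. Therefore the Legendrians $\Lambda_{V_j}$ lie in infinitely many isotopy classes.
\end{proof}

\end{document}
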